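# The Crossover Scale of Effective Topology in 2D Lorentzian Quantum Gravity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine analytically the scale at which coarse-graining changes the topology of two-dimensional causal dynamical triangulations. For toroidal spacetimes with $N$ triangles and time extension of order $\sqrt N$, this scale is $\sqrt N/(\log N)^{3/2}$, up to constant factors. Below it the coarse-grained geometry is exactly a torus, and above it the geometry collapses to a circle, for every choice of vertex sample. This proves the numerically observed absence of local effective topology and corrects the reported $\sqrt N$ scaling by a logarithmic factor. The main step is to show that two vertices $x$ edges apart in a spatial slice have geodesic distance of order $x/(\log x)^{3/2}$. The best previous bounds were $x\,e^{-O(\sqrt{\log x})}$ and $o(x)$.

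## 1 Lattice quantum gravity and spatial distances

Causal dynamical triangulations (CDT) define the gravitational path integral as a sum over piecewise flat spacetimes with a global time slicing [1]. In two dimensions the dynamics of the slice volumes is exactly solvable. Observables built from geodesic distances lie outside this solution, because a shortest path between two points of a slice need not stay in that slice.

One such observable is the *effective homology* of van der Duin, Loll, Schiffer and Silva [2,3], given by the Betti numbers of a geometry coarse-grained at resolution $\delta$. Their simulations of 2D CDT show a plateau on which the Betti numbers are those of the original torus, followed by a drop of $\langle\beta_1\rangle$. They report that the plateau grows roughly in proportion to the square root of the volume. We will prove that the plateau exists and find its true asymptotic length.

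This requires a precise estimate of spatial distances. Curien, Hutchcroft and Nachmias [4] proved that the diameter of the slice at height $r$ in the infinite causal triangulation is at least $r\,e^{-C\sqrt{\log r}}$ and is $o(r)$. Their upper bound comes with no rate, and we know of no later improvement of either bound. We close this gap by showing that the order is $r/(\log r)^{3/2}$.

Sec. 2 recalls the coarse-graining and states the main result. Sec. 3 introduces a half-plane model, whose distances we bound from above and below in Sec. 4. In Sec. 5 we return to the torus and determine its effective homology, and Sec. 6 concludes. Appendix A proves a martingale estimate, and Appendix B controls the slice volumes. Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2 Introducing the crossover scale

We use the ensemble of [2]. It consists of causal triangulations $T$ of the torus with $N$ triangles and $\tau$ slices of lengths $\ell(t)$, weighted by the inverse order of the automorphism group. The number $N$ is even, and $\tau^2/N$ stays in a fixed compact subset of $(0,\infty)$. We allow all $\ell(t)\ge1$. Requiring $\ell(t)\geq3$, or that $T$ be simplicial, will turn out to exclude only an event of vanishing probability.

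A *sample* at integer resolution $\delta$ is a set of vertices, called seeds, with two properties. Their mutual link distances are at least $\delta$, and every vertex is within distance $\delta-1$ of a seed. Each seed has its own colour, and every other vertex takes the colour of a neighbour one step closer to the sample. Ties may be broken in any way.

The *Voronoi cell* of a seed is the union of the barycentric dual cells of the vertices of its colour. The coarse-grained complex $T_\delta$ has a vertex for each cell, an edge for each boundary segment between two cells, and a triangle for each triple point. Unlike [2], we do not discard complexes without triangles. Set

$$\delta_N=\frac{\sqrt N}{(\log N)^{3/2}} .$$

**Theorem 1.** *For every $K>1$ there are $c,C>0$ such that, for all large $N$, the following hold with probability at least $1-1/K$, simultaneously for all samples and colourings.*

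*(a) For all $\delta\le c\,\delta_N$, the complex $T_\delta$ is homeomorphic to the torus, so $(\beta_0,\beta_1,\beta_2)=(1,2,1)$.*

*(b) For all $C\delta_N\le\delta\le\tau/2$, the complex $T_\delta$ is a closed chain of edges, so $(\beta_0,\beta_1,\beta_2)=(1,1,0)$.*

*(c) The shortest noncontractible loop of $T$ has length between $c\,\delta_N$ and $C\delta_N$.*

Collapsing the Voronoi cells gives a map $T\to T_\delta$. Because the cells are connected, every edge loop of $T_\delta$ lifts, so $\beta_1\le2$ always. The theorem therefore also gives $\langle\beta_1\rangle\to2$ when $\delta/\delta_N\to0$, and $\langle\beta_1\rangle\to1$ when $\delta/\delta_N\to\infty$ with $\delta\le\tau/2$.

## 3 Quantum geometry on a half-plane

The half-plane $H$ is a variant of the quarter-plane model of [4]. It has vertices $(t,x)$ with $t\in\mathbb Z$ and $x\ge0$, and spacelike edges from $(t,x)$ to $(t,x+1)$. Strip $t$, between slices $t$ and $t+1$, is encoded by independent fair signs $\sigma_t(j)$, $j\ge1$. Its $j$th triangle has its base on slice $t$ if $\sigma_t(j)=+1$, and on slice $t+1$ otherwise. We write $d$ for the link distance and $o=(0,0)$.

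**Theorem 2.** *For every $a>0$ there are $c,C>0$ such that, for all large $x$, with probability at least $1-x^{-a}$,*

$$c\,\frac{x}{(\log x)^{3/2}}\le d\big(o,(0,x)\big)\le C\,\frac{x}{(\log x)^{3/2}} .$$

The exponent has a heuristic explanation. By leaving its slice, a path saves a signed count of the triangles it sweeps over. In a flat plane, the most white noise that a curve of length $L$ can enclose is of order $L(\log L)^{3/4}$. This goes back to Leighton and Shor [6] and Talagrand [7], with recent developments in [8,9,10]. If each step of our path advances by $\rho$ spatial edges, areas are multiplied by $\rho$. Self-consistency then demands $\rho L\approx\sqrt\rho\,L(\log L)^{3/4}$, or $\rho\approx(\log L)^{3/2}$.

We borrow from this literature the use of triangular bumps for one bound and of ellipsoid chaining for the other. Its theorems do not apply directly, since here the noise also creates the geometry in which the paths live.

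### 3.1 Defining walkers

Let $R$ move a vertex one step to the right. Let $U$ and $D$ move it to its rightmost neighbour in the slice above and below. A vertical move between $(t,x)$ and $(t+1,y)$ has *index* $j=x+y+1$. For $U$ this is the position of the $(x+1)$th plus sign of strip $t$. For $D$ it is the position of the $(y+1)$th minus sign. With $S_t(j)=\sum_{i\le j}\sigma_t(i)$, the spatial coordinate changes by

$$1\ \text{ under }R,\qquad 1-S_t(j)\ \text{ under }U,\qquad 1+S_t(j)\ \text{ under }D. \tag{1}$$

An *itinerary* is a finite sequence of heights $\varphi(0)=0,\varphi(1),\dots$ with increments $0,+1,-1$. A *walker* follows it using the moves $R,U,D$ respectively. A *timeline* is a path of timelike edges that meets each slice once. The vertices $U^iq$ and $D^iq$ form a timeline $\Gamma(q)$, and we let $c_t(q)$ be the index at which it crosses strip $t$. Three properties will be used repeatedly.

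**(i) Retraction.** For a timeline $(t,f_t)$, the maps $x\mapsto\min(x,f_t)$ and $x\mapsto\max(x,f_t)$ do not increase distances, because timelike edges do not cross. Hence two vertices on one side of a timeline are joined by a geodesic on that side. It also follows that $d(o,(t,x))$ is nondecreasing in $x$.

**(ii) Order.** The three moves preserve the left-right order within a slice, and both $DUq$ and $UDq$ lie strictly to the right of $q$. By induction, a nonempty itinerary that returns to its initial height moves a walker strictly to the right. Thus a walker crosses any given strip at increasing indices, and no $c_t$ decreases along its walk. Moreover, any edge path ends at or to the left of the walker that has the same starting point and the same heights.

**(iii) Markov property.** Call the signs $\sigma_t(j)$ with $j\le c_t(q)$ *behind* $q$, and the others *ahead* of $q$. The signs ahead determine the part of $H$ to the right of $\Gamma(q)$ as seen from $q$, because its first triangle in each strip is fixed by the definition of $U$ and $D$. The signs behind determine the part to the left. By (ii), they also determine every walk that ends in the slice of $q$, at or to the left of $q$.

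A random vertex $q$ is a *stopping vertex* if each event $\{q=z\}$ is determined by the signs behind $z$. Deterministic vertices and end points of walkers with fixed itineraries are examples. The signs ahead of a stopping vertex are again independent and fair, and are independent of those behind. This follows by summing over the values of $q$ and the $c_t(q)$, since only finitely many strips will ever matter.

### 3.2 Comparing two walkers

The *excess* of an itinerary is the final spatial coordinate of its walker from $o$, minus its number of moves. Appending moves $R$ leaves it unchanged, so we regard itineraries as eventually constant. For two itineraries with the same final height, let $M(\varphi,\psi)$ be the excess of $\varphi$ minus that of $\psi$, and put

$$A=\sum_i|\varphi(i)-\psi(i)| .$$

**Lemma 3.** *Suppose that $\varphi$ and $\psi$ each have at most $V\ge1$ vertical moves. Then for $p\ge2$,*

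$$P\big(|M|>C(\sqrt{pA}+pV)\big)\le e^{-p}. \tag{2}$$

*If in addition $A\ge C_0V^2$ and no strip is crossed more than twice in total, then*

$$P\big(M\ge c_0\sqrt A\big)\ge c_0. \tag{3}$$

*The constants $C,C_0,c_0$ are absolute.*

The proof is in Appendix A. By (iii), the lemma also applies to walkers started at any stopping vertex.

## 4 Estimating spatial distances

### 4.1 Constructing shortcuts

We first prove the upper bound of Theorem 2. A *straight* itinerary of integer duration $s$ and real rise $v$, with $|v|\le s$, has the form

$$i\mapsto\lfloor y+vi/s\rfloor-\lfloor y\rfloor,\qquad y\in\mathbb R .$$

Cutting it at integer times gives straight pieces of the same slope. Its *span* is the distance between the two ends of its walk. By (i) and (iii), the spans of consecutive pieces of any fixed itinerary are independent, and each has the same law as for a walker from $o$.

Define the functions, all homogeneous of degree one in $(s,v)$,

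$$P_\varepsilon=\sqrt{\varepsilon^2s^2+v^2},\qquad F_\varepsilon=(2-\sqrt\varepsilon)P_\varepsilon,\qquad W_\varepsilon=\frac{\varepsilon^2s^2}{P_\varepsilon}.$$

We will fix constants in the following order: $\theta$ small, an integer $B$ large, $\kappa$ small, $\varepsilon_0$ small, and $s_0$ large. Let $\varepsilon_{k+1}=\varepsilon_k(1-\kappa\varepsilon_k^{2/3})$ and $s_k=(4B)^ks_0$. We prove the following by induction.

$(\mathrm H_k)$ *For every straight itinerary with $s\ge s_k$, there is a random variable $Y\ge\varepsilon_0\cdot\mathrm{span}$ with mean at most $F_{\varepsilon_k}$ and standard deviation at most $\varepsilon_k^{2/3}W_{\varepsilon_k}$.*

By adding a constant, we may assume that the mean equals $F_{\varepsilon_k}$. By taking the conditional expectation given the span, we may assume that $Y$ is a function of the span. For $k=0$ the constant $Y=F_{\varepsilon_0}$ works, since the span is at most $s$.

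Assume $(\mathrm H_k)$ and let $s\ge s_{k+1}$. Write $\varepsilon=\varepsilon_k$, $\varepsilon'=\varepsilon_{k+1}$, $\eta=\varepsilon^{2/3}$ and $W=W_\varepsilon(s,v)$. We have

$$\partial_\varepsilon F_\varepsilon=(2-\sqrt\varepsilon)\,\frac{\varepsilon s^2}{P_\varepsilon}-\frac{P_\varepsilon}{2\sqrt\varepsilon},$$

and $\varepsilon s^2/P_\varepsilon$ increases with $\varepsilon$. Therefore

$$F_{\varepsilon'}\ge F_\varepsilon-2\kappa\eta W\ \text{ always},\qquad F_{\varepsilon'}\ge F_\varepsilon\ \text{ if }|v|\ge2\varepsilon^{3/4}s. \tag{4}$$

Also $\varepsilon'^{\,2/3}W_{\varepsilon'}\ge\eta W/2$, so it suffices to achieve standard deviation $\eta W/2$.

Cut the itinerary into $2B$ nearly equal pieces, and let $Y_0$ be the sum of their variables from $(\mathrm H_k)$. It has mean $F_\varepsilon$ and, by independence, standard deviation at most $\eta W/\sqrt B$. If $|v|\ge2\varepsilon^{3/4}s$, then (4) shows that $Y=Y_0$ works.

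For $|v|<2\varepsilon^{3/4}s$ we offer the walker a second route. Put

$$a=\theta^2\eta^2s,\qquad g=\tfrac14c_0\theta\eta s,\qquad s'=\lceil(s-g)/2\rceil .$$

Both $a$ and $g$ are large, uniformly in $k$, when $s_0$ is large. The *bent* itinerary starts from the same $y$ and has two straight legs, each of duration $s'$, with rises $v/2+a$ and $v/2-a$. It has the same final height as the straight one, and between $g/2$ and $g$ fewer moves.

At times in $[s'/2,3s'/2]$ the two heights differ by at least

$$a/2-|v|g/s-1\ge a/4,$$

since $|v|g/(sa)\le\varepsilon^{1/12}/\theta$. Hence $A\ge as/16$. Each itinerary has at most $V=3\varepsilon^{3/4}s$ vertical moves, so $A\ge C_0V^2$ for small $\varepsilon_0$. Each strip is crossed at most three times in total, and an even number of times, hence at most twice.

By (3), there is an event $\mathcal G$ of probability at least $c_0$ on which the bent walker gains an excess of at least $g$. It then ends at or to the right of the straight walker. By (i), its span is at least the straight span.

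Cut each leg into $B$ nearly equal pieces, and let $Y_1$ be the sum of their variables. Its standard deviation is at most $C\eta W/\sqrt B$, and

$$E\,Y_1=\tfrac12\big[F_\varepsilon(2s',v+2a)+F_\varepsilon(2s',v-2a)\big].$$

Since $g\ll s$ and $a\ll\varepsilon s$, between these arguments and $(s,v)$ the functions $P_\varepsilon$ and $W_\varepsilon$ change by a factor close to one. Their derivatives satisfy

$$\partial_sP_\varepsilon=W_\varepsilon/s,\qquad 0\le\partial_v^2P_\varepsilon\le W_\varepsilon/(\varepsilon s)^2,$$

and $a^2/(\varepsilon s)^2=\theta^4\eta$. Taylor's formula gives, for $\Delta=EY_0-EY_1$,

$$(c\theta-C\theta^4)\,\eta W\le\Delta\le C\theta\,\eta W .$$

Fix $\theta$ so that $c\theta\eta W/2\le\Delta\le\eta W/4$.

Let $Y=Y_1$ on $\mathcal G$ and $Y=Y_0$ otherwise. Then $Y\ge\varepsilon_0\cdot\mathrm{span}$. Whatever the correlations between $\mathcal G$, $Y_0$ and $Y_1$,

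$$\big\|Y-F_\varepsilon+\Delta\,\mathbf 1_{\mathcal G}\big\|_2\le C\eta W/\sqrt B .$$

For $B$ large, $Y$ therefore has standard deviation at most $\eta W/2$ and mean at most $F_\varepsilon-c_0\Delta/2$. For $\kappa$ small, (4) now gives $(\mathrm H_{k+1})$.

The quantity $\varepsilon_k^{-2/3}$ increases by at least $2\kappa/3$ at each step, so $\varepsilon_k\le Ck^{-3/2}$. Taking $v=0$ and the largest $k$ with $s_k\le s$, we obtain

$$E\,d\big(o,(0,s)\big)\le Cs/(\log s)^{3/2}.$$

Finally, cover $[0,x]$ by intervals of length $s=\lceil\sqrt x\rceil$. Their spans are independent and at most $s$. Hoeffding's inequality and (i) give the upper bound of Theorem 2, with failure probability at most $\exp(-c\sqrt x/(\log x)^3)$.

### 4.2 Excluding better shortcuts

Fix a large integer $b$, and put

$$n=b^4,\qquad\rho=b^6=n^{3/2},\qquad h_k=b^k,\qquad r_k=h_k/n .$$

Constants in this subsection do not depend on $b$. We will show, for some absolute $c>0$ and all integers $L$ with $b\le L\le e^{cn}$, that

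$$P\big(d(o,(0,x))\le L\text{ for some }x>3\rho L\big)\le e^{-n}. \tag{5}$$

The lower bound of Theorem 2 follows by taking $n$ of the order of a large multiple of $\log x$, and $L=\lceil x/3\rho\rceil-1$.

A *profile* is a piecewise linear, 1-Lipschitz function $f$ on $[0,\infty)$ that vanishes at $0$ and at all large times. Its itinerary is $i\mapsto\lfloor f(i/\rho)\rfloor$. Let $\rho X(f)$ be the excess of this itinerary, and let $I(f)=\int f'^2$ be the *energy*.

A profile has *level $k$* if it consists of linear *ramps* of duration $h_k$ and constant *plateaus*, with all their end times and end heights in $r_k\mathbb Z$. Note that $\rho r_k$ is an integer.

Given a path of length at most $L$ from $o$ to $(0,x)$, replace each edge by a ramp of duration one with the same change of height. This gives a profile $f_0$ of level 0, supported in $[0,L]$, with $I(f_0)\le L$. By (ii),

$$x\le\rho L+\rho X(f_0).$$

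We will raise the level step by step until the profile vanishes, and deduce that $X(f_0)\le2L$.

#### 4.2.1 Cutting a profile into blocks

Write $h=h_{k+1}$, $r=r_{k+1}$ and $m=m_k=\lceil10L/h\rceil$. Let $f_k$ have level $k$ and be supported in $[0,m(h-2r)]$. Cut it into $m$ windows of duration $h-2r$. Let $y_0,\dots,y_m$ be its heights at the cuts, rounded down to $r\mathbb Z$.

Extend the $i$th piece at both ends by linear pieces of duration $r$, so that it runs from $y_{i-1}$ to $y_i$. We call the result a *block* $w_i:[0,h]\to\mathbb R$. Concatenating the blocks gives $f_k$ with closed detours inserted. This adds $2mr$ to the duration and at most $2mr$ to the energy. By (ii), it does not move the end point to the left.

The *chord* of a block is the linear function with the same end values. The energy of the block exceeds that of its chord by an amount in $[0,h]$. Round this amount up to a positive multiple $\xi_i$ of $r$, and call $(y_{i-1},y_i,\xi_i)$ the *type* of the block.

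Since $y_0=0$, there are at most $(3n^2)^m$ sequences of types. Each type contains at most $\exp(Cb\log n)$ blocks. Indeed, a block is specified by its initial detour and by the positions and rises of at most $b+1$ ramps, and each of these data has at most $Cbn$ possible values.

#### 4.2.2 Replacing a block by its chord

Fix a type $(y,y',\xi)$, and let $\mathcal W$ consist of its blocks and their common chord. Start all their walkers at one stopping vertex. Let $\rho G\ge0$ be the largest amount by which one of them ends to the right of the chord's walker. We claim that for every $u\ge0$, with probability at least $1-e^{-u}$,

$$G\le\xi+1+Ch\Big(\frac{\log n+u^{2/3}}{n}+\frac{u\log^2n}{\rho}\Big). \tag{6}$$

Let $\|\cdot\|$ be the $L^2$ norm for the normalized measure on $[0,h]$. Each $w\in\mathcal W$ has at most $Ch$ vertical moves. Any two members satisfy

$$A\le\rho h\,(\|w-w'\|+3),$$

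where the constant 3 accounts for rounding. Expand $w$ minus the chord in the orthonormal sine basis, with coefficients $\alpha_i$. Parseval's identity gives $\sum_ii^2\alpha_i^2\le h\xi$.

We use the following case of Talagrand's ellipsoid theorem [7, Theorem 4.1.11]. The ellipsoid $\{\sum_i i^2\alpha_i^2\le\varrho^2\}\subset\ell^2$ has a sequence of nested partitions, the zeroth trivial and the $j$th with at most $2^{2^j}$ cells, such that for every point

$$\sum_{j\ge0}(2^j\omega_j)^2\le C\varrho^2. \tag{7}$$

Here $\omega_j$ is the diameter of the cell containing that point in the $j$th partition. We take $\varrho^2=h\xi$.

Let $J\geq1$ be minimal with $2^{2^J}\ge|\mathcal W|$. Then $2^J\le Cb\log n$ and $J\le C\log n$. Choose a representative from $\mathcal W$ in each cell that meets $\mathcal W$, taking the chord for the zeroth partition. For $j<J$ let $\pi_jw$ be the representative of the cell of $w$, and put $\pi_Jw=w$.

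There are at most $2^{2^{j+1}}$ pairs $(\pi_{j-1}w,\pi_jw)$. Apply (2) to each with $p=u+2^{j+2}$. Outside an event of probability $e^{-u}$, we get for every $w$

$$M(w,\mathrm{chord})\le C\sum_{j=1}^J\Big[\sqrt{(u+2^j)\,\rho h\,(\omega_{j-1}+3)}+(u+2^j)h\Big].$$

By (7) and Hölder's inequality,

$$\sum_{j<J}\sqrt{2^j\omega_j}\le CJ^{3/4}(h\xi)^{1/4},\qquad\sum_j\sqrt{\omega_j}\le C(h\xi)^{1/4}.$$

Consequently

$$G\le C\,\frac{h^{3/4}}{\sqrt\rho}\,(J^{3/4}+\sqrt u)\,\xi^{1/4}+C\sqrt{\frac h\rho}\,\big(J\sqrt u+2^{J/2}\big)+C\,\frac h\rho\,(Ju+2^J).$$

Use $z\xi^{1/4}\le\xi+z^{4/3}$ on the first term and $z\le1+z^2$ on the second. Since $\rho^{2/3}=n$ and $b/\rho\le1/n$, this proves (6).

#### 4.2.3 Summing over blocks and levels

Fix a sequence of types, and set $q_0=o$. Let $G_i$ be the variable $G$ for the $i$th type, started at $q_{i-1}$, and let $\hat G_i$ be $G_i$ rounded up to $r\mathbb Z$. Define $q_i$ by following the $i$th chord from $q_{i-1}$ and then making $\rho\hat G_i$ moves $R$.

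Every walk entering the definition of $G_i$ ends at or to the left of $q_i$. By (iii), $q_i$ is a stopping vertex and the $G_i$ are independent. They are therefore dominated by the right-hand side of (6), evaluated at independent standard exponential variables $u_i$.

We have $P(\sum u_i>S)\le2^me^{-S/2}$ and $\sum u_i^{2/3}\le m^{1/3}(\sum u_i)^{2/3}$. Take $S=Cm\log n+4n$, with $C$ large enough to absorb the number of type sequences. With probability at least $1-e^{-2n}$, *every* sequence of types then satisfies

$$5mr+\sum_i(\hat G_i-\xi_i)\le\lambda_k:=C\Big(m+\frac{mh\log n}{n}+\frac{h\,m^{1/3}}{n^{1/3}}\Big). \tag{8}$$

On this event, define $f_{k+1}$ as the concatenation of the chords of the blocks of $f_k$, the $i$th followed by a plateau of duration $\hat G_i$. It has level $k+1$, and its walker passes through the $q_i$. By (ii) and induction on $i$, the walker of the concatenated blocks finishes its $i$th block at or to the left of $q_i$.

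The total inserted duration is $z_k=2mr+\sum\hat G_i$. The new energy is at most $I(f_k)+2mr-\sum(\xi_i-r)$. Together with (8), this gives

$$X(f_k)\le X(f_{k+1})+z_k,\qquad z_k+I(f_{k+1})\le I(f_k)+\lambda_k. \tag{9}$$

The end of the support advances by at most $h+z_k$.

Let $k_*$ be minimal with $h_{k_*}\ge10L$. For $k\le k_*-2$ we have $m_kh_{k+1}\le20L$. For $k=k_*-1$ we have $m_k=1$ and $h_{k+1}\le10bL$. Using $\log n=4\log b$ and summing geometric series,

$$\sum_{k<k_*}\lambda_k\le CL\Big(\frac1b+\frac{\log L+b\log n}{n}+\frac b{n^{1/3}}\Big)\le L,$$

provided $b$ is large and $b\le L\le e^{cn}$ with $c$ small.

By (9), every partial sum of the $z_k$ is at most $I(f_0)+L\le2L$. The support of $f_k$ thus ends before $3L+2h_k\le m_k(h_{k+1}-2r_{k+1})$, which justifies each step of the construction. The last step has a single block with $y_0=y_1=0$, so $f_{k_*}=0$. Hence $X(f_0)\le2L$ and $x\le3\rho L$.

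The failure probability is at most $k_*e^{-2n}\le e^{-n}$. This proves (5) and completes the proof of Theorem 2.

## 5 Determining the effective homology

### 5.1 Returning to the torus

Label the slices of $T$ cyclically and mark a uniformly chosen vertex of slice 0. Cut $T$ along that slice, and along the path that always takes the leftmost upward edge from the marked vertex. Each strip becomes a word with $\ell(t)$ plus signs and $\ell(t+1)$ minus signs, ending in a plus.

The marked torus is determined by these words and one of $\ell(0)$ twists. The number of twists cancels the probability $1/\ell(0)$ of the mark, so the sequence of words is uniformly distributed.

The same words occur in $H$. Start from $\ell(0)=\ell$, read strip $t$ up to its $\ell(t)$th plus sign, and let $\ell(t+1)$ be the number of minus signs read. Call the resulting law $P_\ell$. Under it, $\ell(t)$ is a Galton–Watson process with geometric offspring of mean one, as in [5]. Each word sequence of volume $N$ has probability $2^{-N}$, so for any event $\mathcal E$ concerning the words,

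$$\mathrm{Prob}(\mathcal E)=\frac1Z\sum_{\ell=1}^NP_\ell\big(\mathcal E,\ \ell(\tau)=\ell,\ \text{volume}=N\big), \tag{10}$$

where $Z$ is the normalization. In Appendix B we show that $Z\ge c/N$ and that, for large $K$,

$$\mathrm{Prob}\big(\tau/K^2\le\ell(t)\le K^3\tau\text{ for all }t\big)\ge1-C/K. \tag{11}$$

Let $\Lambda(t)$ be the distance between the two ends of slice $t$ in the cut-open geometry. Apply Theorem 2 with $a=24$ in all slices $\tau/4\le t\le3\tau/4$ and for all $N^{1/4}\le x\le N$. Under $P_\ell$, the total failure probability is at most $\tau N^{-5}$. Geodesics of length $o(\tau)$ from these slices stay between slices $0$ and $\tau$, and by (i) they can be chosen inside the cut-open geometry.

Passing to the torus through (10) costs a factor of at most $CN^2$. Repeating the argument for every choice of slice 0 costs a further factor $\tau$. On the event in (11), and outside an event of vanishing probability, we therefore have

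$$c\,\delta_N\le\Lambda(t)\le C\delta_N\qquad(\tau/4\le t\le3\tau/4) \tag{12}$$

for all these cuts, with constants depending on $K$.

A path realizing $\Lambda(t)$ closes up to a noncontractible loop. Conversely, a noncontractible loop shorter than $\tau/4$ cannot wind in time, and it lies in the middle half for some choice of slice 0. It must meet the timelike cut, say in slice $t$. Lift it to the universal cover and retract it onto one fundamental domain by (i). This shows that its length is at least $\Lambda(t)$, and proves Theorem 1(c).

Two further facts follow. The universal cover is a simplicial complex, so $T$ is simplicial once its noncontractible loops have length at least 4. By (i), each vertex of slice $t$ is within distance $\Lambda(t)$ of the cut, so every slice has diameter at most $C\delta_N$. The remaining arguments are deterministic.

### 5.2 Resolutions below the crossover

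Suppose that every noncontractible loop of $T$ has length at least $2\delta$. We show that all Voronoi cells are discs.

The cell of a seed $v$ is a compact surface that deformation retracts onto the subcomplex $K_v$ spanned by the vertices of its colour. The colouring rule provides a spanning tree of $K_v$ rooted at $v$, of depth at most $\delta-1$. So $\pi_1(K_v)$ is generated by closed walks from $v$ of length at most $2\delta-1$. Each consists of a simple cycle and a tail traversed twice. The cycle is contractible in $T$ and hence bounds a disc.

Suppose this disc contains a vertex of another colour. That colour class is connected and avoids the cycle, so its seed $v'$ also lies inside. Lift to the universal cover, and follow timelike edges upward and downward from $v'$. They hit the cycle after $a_+$ and $a_-$ steps, at vertices $p_+$ and $p_-$.

The heights of $p_+$ and $p_-$ differ by $a_++a_-$, so the closed walk needs at least that many steps between them. Thus

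$$2\,d(v,v')\le d(v,p_+)+a_++a_-+d(p_-,v)\le2\delta-1 .$$

This contradicts $d(v,v')\ge\delta$. The disc therefore lies in $K_v$, so $K_v$ is simply connected and the cell is a disc.

No boundary segment can be a full circle, since two discs would then form a sphere. The Voronoi decomposition is therefore a cell decomposition of the torus, and so is its dual $T_\delta$. With part (c), this proves Theorem 1(a).

### 5.3 Resolutions above the crossover

Suppose that every slice has diameter less than $\delta/2$, and that $\delta\le\tau/2$. There are at least two seeds, because no ball of radius $\delta-1$ meets all slices.

Every vertex in the slice of a seed is at distance less than $\delta/2$ from that seed, and more than $\delta/2$ from all the others. The seeds thus lie in distinct slices, each of a single colour. These slices cut $T$ into cylinders.

Since colour classes are connected, each cylinder contains only the two colours of its boundaries, and each of them forms one connected region. There are consequently no triple points. The two regions meet along a single circle, because $j$ disjoint circles cut a cylinder into $j+1$ pieces.

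It follows that $T_\delta$ is a cycle with one vertex per seed. This proves Theorem 1(b).

### 5.4 The infinite triangulation

Theorem 2 also settles the order of the quantity studied in [4]. Let $\mathrm{Girth}_r$ be the diameter of slice $r$ in the uniform infinite causal triangulation. The first $s$ strips of this triangulation have the law $P_1$ weighted by $\ell(s)$, and $\ell(r)/r$ converges in law to a strictly positive variable [5].

**Corollary 4.** *The random variable $\mathrm{Girth}_r\,(\log r)^{3/2}/r$ and its reciprocal are both tight as $r\to\infty$.*

To see this, apply Theorem 2 and (iii) to all pairs $x<x'\le r^2$ of slice $r$ with $x'-x\ge\sqrt r$. Choose $a$ so that the total failure probability is at most $r^{-3}$. Since $E_1\,\ell(2r)^2=O(r)$, the Cauchy–Schwarz inequality shows that it still tends to zero after weighting.

The upper bound follows as in Sec. 5.1. For the lower bound, take a path of length less than $r$ from the middle vertex of the slice to the vertex on the cut. It lifts and retracts to a path from the middle vertex to one of the two ends of the cut-open slice. Its length is therefore at least $c\,\ell(r)/(\log r)^{3/2}$.

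## 6 Conclusions and Outlook

The effective topology of 2D Lorentzian quantum gravity on the torus changes at resolutions of order $\sqrt N/(\log N)^{3/2}$. Below this scale there are no local pinchings at all, because every vertex lies on a geodesic in the time direction. Above it, space is no longer resolved and only the time circle remains, although $\delta$ can still be a vanishing fraction of both the time extension and the length of every slice.

The power $1/2$ reported in [2] is thus correct, but the plateau is asymptotically shorter than any fixed multiple of $\sqrt N$. Over the volumes simulated there, $(\log N)^{3/2}$ changes by only about 30%. Our constants are not explicit, so the theorem makes no quantitative prediction at those volumes.

We have not determined the shape of $\langle\beta_1\rangle$ inside the crossover window, or shown that $d(o,(0,x))\,(\log x)^{3/2}/x$ converges to a constant. The methods of [10] may help with the latter. Our proofs use the independent signs of CDT, so they cover neither the general offspring laws of [4] nor the Euclidean model of [2].

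## Appendix A

Here we prove Lemma 3. Let $a_t(j)$ be 1 if the walker of $\varphi$ is above strip $t$ after all its crossings of that strip with index less than $j$, and 0 otherwise. Define $a'_t(j)$ in the same way for $\psi$. By (1), the excess of $\varphi$ is $\sum_{t,j}\sigma_t(j)\,(a_t(j)-a_t(\infty))$. The final heights agree, so

$$M=\sum_{t,j}\sigma_t(j)\,\big(a_t(j)-a_t'(j)\big).$$

Let $Q$ be the number of nonzero terms. Both $M$ and $Q$ have all moments. Indeed, the index of a move from coordinate $x$ is at most $x+1$ times a random variable that depends only on the strip and has all moments.

**The sum is a martingale.** Sweep a timelike path, the *front*, across the slices $-V,\dots,V$, starting from $x=0$. Let $e_t$ be the number of triangles of strip $t$ to its left. We keep the signs with $j\le e_t+1$ revealed.

Choose the lowest slice whose upper strip shows a plus as its next sign, or the top slice if there is none. Its lower strip, if any, shows a minus. The front can therefore advance by one edge in this slice, and we then reveal the new signs one at a time. Each strip contains both signs infinitely often, so every sign is eventually revealed.

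Moves from vertices strictly to the left of the front have index at most $e_t$. A walker on or to the right of the front stays there, and all its further moves have index greater than $e_t$. Hence $a_t(e_t+1)$ and $a'_t(e_t+1)$ are known before $\sigma_t(e_t+1)$ is revealed. So $M$ is the final value of a martingale with increments bounded by 1 and predictable quadratic variation $Q$.

For such martingales, the Burkholder–Rosenthal inequality of [11, Theorem 4.1] states that for $p\ge2$, with $C$ absolute,

$$\|M\|_p\le C\big(\sqrt p\,\|Q^{1/2}\|_p+p\big). \tag{13}$$

**Bounding the quadratic variation.** For each strip $t$, list the crossings of both walkers in order of move number. Pair the first with the second, the third with the fourth, and so on. There are at most $V$ pairs in all.

Consider a pair with move numbers $i\le i'$ and indices $j,j'$. The intervals $[i,i')$ make up exactly the times at which the two itineraries are on opposite sides of the strip. Hence $\sum_{\rm pairs}(i'-i)=A$.

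A term of $M$ is nonzero precisely when an odd number of crossings of its strip have smaller index. Therefore

$$Q\le\sum_{\rm pairs}|j'-j|, \tag{14}$$

with equality if no strip is crossed more than twice.

An index is one more than the sum of the coordinates of the lower and upper ends of its move. This gives

$$j'-j=2(i'-i)+M_t+M_{t+1}. \tag{15}$$

Here $M_s$ is the quantity $M$ for the two itineraries obtained by stopping at the end of each of the two moves that lies in slice $s$.

These stopped itineraries enclose area at most $A$. Before time $i$, their difference is either zero or that of $\varphi$ and $\psi$. From time $i'$ on it vanishes. In between, it is $|\varphi-s|$ or $|\psi-s|$, and both are at most $|\varphi-\psi|$ because $s$ lies between the two heights.

Let $\mu$ be the maximum of $\|M\|_p$ over the finitely many pairs of itineraries with equal final heights, a given bound on the duration, at most $V$ vertical moves each, and area at most $A$. By (14) and (15), each such pair has $\|Q\|_p\le2A+2V\mu$. Then (13) gives

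$$\mu\le C\big(\sqrt{p(2A+2V\mu)}+p\big),\qquad\text{so}\qquad\mu\le C\big(\sqrt{pA}+pV\big).$$

Markov's inequality yields (2).

Under the additional hypotheses, (14) is an equality. For $C_0$ large,

$$EM^2=EQ\ge2A-CV(\sqrt A+V)\ge A .$$

Also $EM=0$ and $EM^4\le CA^2$. Hölder's inequality gives $EM^+=\frac12E|M|\ge c\sqrt A$, and the Paley–Zygmund inequality gives (3).

## Appendix B

Here we prove $Z\ge c/N$ and (11). The generating functions are standard [1,12], and we derive the forms we need.

Give weight $\zeta$ to each triangle and $y$ to each edge of the last slice. Under $P_\ell$, the generating function of $s$ strips is $\chi_s(y)^\ell$, where $\chi_s$ is the $s$th iterate of $\chi(y)=\zeta/(2-\zeta y)$.

**The normalization.** For $0<\zeta<1$, the map $\chi_\tau$ sends the closed unit disc into its interior. Its unique fixed point there is $\Phi=(1-\sqrt{1-\zeta^2})/\zeta$, and $\chi'(\Phi)=\Phi^2$. Hence

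$$\sum_{\ell\ge1}[y^\ell]\,\chi_\tau(y)^\ell=\frac1{2\pi i}\oint_{|y|=1}\frac{dy}{y-\chi_\tau(y)}-1=\sum_{k\ge1}\Phi^{2k\tau},$$

and $Z$ is the coefficient of $\zeta^N$. The function $\Phi$ generates the first-passage times of simple random walk. Keeping only $k=1$, the hitting-time theorem gives

$$Z\ge\frac{2\tau}N\,2^{-N}\binom N{N/2+\tau}\ge\frac cN .$$

**A local bound.** Start a simple random walk at 1, with weight $\zeta$ per step. Stop it at 0, and return it to $s$ with weight $y$ whenever it reaches $s+1$. Its generating function obeys the recursion $\chi_s=\frac\zeta2(1+\chi_{s-1}\chi_s)$ with $\chi_0=y$, and therefore equals $\chi_s$. Decomposing at the visits to $s+1$,

$$\chi_s(y)=\alpha+\frac{\gamma^2y}{1-\alpha y}.$$

Here $\alpha(\zeta)$ and $\gamma(\zeta)$ generate the exit times from $\{1,\dots,s\}$ at $0$ and at $s+1$, and $\gamma(1)=1-\alpha(1)=1/(s+1)$.

Every coefficient of $\gamma$ is at most $Cs^{-3}$. The walk must first reach the midpoint, which has probability $O(1/s)$. It must then complete a first passage over a distance of order $s$ at a prescribed time, which has probability $O(1/s^2)$ by the hitting-time theorem.

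For $\ell'\ge1$, the coefficient $[y^{\ell'}]\chi_s^\ell$ is $\gamma$ times a series in $\zeta$ with nonnegative coefficients. At $\zeta=1$ this series is at most 1. Indeed, given survival, $\ell(s)$ is a sum of independent geometric variables whose atoms are at most $\gamma(1)$. Thus, uniformly in $\ell,\ell'\ge1$ and $N'$,

$$P_\ell\big(\ell(s)=\ell',\ \text{volume of the }s\text{ strips}=N'\big)\le Cs^{-3}. \tag{16}$$

**The slice lengths.** Let $s=\lfloor\tau/4\rfloor$, and let $\mathcal E$ be the event that $\ell(t)<\tau/K^2$ or $\ell(t)>K^3\tau$ for some $t\le\tau/2$. Apply (16) to the last $s$ strips in (10). Since $1/Z\le C\tau^2$,

$$\mathrm{Prob}\big(\mathcal E,\ \ell(0)\le K\tau\big)\le CK\max_{\ell\le K\tau}P_\ell\big(\mathcal E,\ \ell(\tau-s)>0\big).$$

A population below $\tau/K^2$ survives $\tau/4$ further generations with probability at most $4/K^2$. By Doob's inequality, a population starting from at most $K\tau$ exceeds $K^3\tau$ with probability at most $1/K^2$. The right-hand side is therefore at most $C/K$.

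By cyclic symmetry, $\ell(0)$ has mean $N/2\tau$, so $\mathrm{Prob}(\ell(0)>K\tau)\le C/K$. The same symmetry covers the other half of the slices, which proves (11).
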